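\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{externalTheorem}{Theorem}
\renewcommand{\theexternalTheorem}{\Alph{externalTheorem}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\R^N}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{supp}

\title{Smoothness of $p$-Harmonic Functions at Critical Points\\
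as $p$ Tends to $1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in dimension $N\le7$, the flux $|\na u|^{p-2}\na u$ of a
$p$-harmonic function satisfies a H\"older estimate whose exponent and
constant do not depend on $p\in(1,2]$. It follows that $p$-harmonic functions
have at least $\gamma/(p-1)$ continuous derivatives, with $\gamma=\gamma(N)>0$,
also at their critical points. Both statements fail for every $N\ge8$. The
estimate holds for a class of radial Lagrangians with no uniform lower bound on
the ellipticity ratio. It thus provides H\"older continuous calibrations, and
H\"older continuous fluxes across the critical set of minimizers of
non-differentiable functionals.
\end{abstract}

\begin{center}
{\scriptsize\textbf{MSC:} 35B38, 35B65, 35J92, 49Q05.}
\end{center}

\section{Introduction}

\subsection{Motivations: the $p$-Laplace equation near $p=1$.}
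Let $\Om$ be a domain in $\RN$, $N\ge2$, and let $u$ be a local minimizer of
\begin{equation}\label{defJ}
\cJ(u)=\int_\Om f(|\na u|)\,dx .
\end{equation}
The Euler-Lagrange equation says that the \emph{flux}
\begin{equation}\label{flux}
\sigma=f'(|\na u|)\,\frac{\na u}{|\na u|}
\end{equation}
has zero divergence. The ratio between the diffusion across the level surfaces
of $u$ and that along them is the value at $|\na u|$ of
\[
\alpha(\rho)=\frac{\rho f''(\rho)}{f'(\rho)} .
\]
We are interested in the regularity that survives when $\alpha$ becomes
arbitrarily small.

The basic example is $f(\rho)=\rho^p/p$, for which $\alpha\equiv p-1$.
A $p$-harmonic function is smooth away from its critical points, and its
gradient is H\"older continuous (see \cite{DB,Le} for $p<2$). In the plane much
more is known. Iwaniec and Manfredi \cite{IM} computed the optimal number of
derivatives, which is asymptotic to $1/(3(p-1))$ as $p\to1$. Thus planar
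solutions get \emph{smoother} while the equation loses its ellipticity.

This can be understood by means of the \emph{stream function} $v$, whose
gradient is $\sigma$ rotated by a right angle. It is $p/(p-1)$-harmonic, and
becomes $\infty$-harmonic in the limit. Planar $\infty$-harmonic functions are
$C^1$ by a theorem of Savin \cite{Sa}, and $C^{1,\gamma}$ by one of Evans and
Savin \cite{ES}.

For $N\ge3$ there is no stream function, and the methods of \cite{IM} are not
available. The theorem of Evans and Savin is extended to all dimensions in the
recent preprint \cite{OA}, but the limits of the fluxes as $p\to1$ are no longer
related to $\infty$-harmonic functions: they are divergence-free fields of least
maximum modulus, of the kind studied by Backus \cite{Ba} in connection with
calibrations. Precise results on the H\"older exponent are known for $p$ near $2$
(Lee and Lee \cite{LL}), and examples of Kauranen and Siltakoski \cite{KS} show
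that some planar regularity properties are lost in higher dimension. To our
knowledge, neither the continuity of the limit fluxes nor the gain of
derivatives as $p\to1$ has been proved in any dimension $N\ge3$.

The same loss of ellipticity occurs for a fixed Lagrangian with $f'(0)>0$,
since then $\inf\alpha=0$. The critical set of a minimizer may have interior
points, and \eqref{flux} does not define $\sigma$ there. Cecchini and Magnanini
\cite{CM} showed that planar $C^1$ minimizers have no isolated critical points,
and posed the problem of defining a stream function across the critical set.
Under a convergence assumption on approximate minimizers they obtained a
Lipschitz one, that is, a bounded flux. The continuity of $\na u$ for
functionals of this type was proved later by Tsubouchi \cite{Ts}; it does not
give information on $\sigma$ inside the critical set.

\subsection{Main results.}
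We assume that $f\in C^1([0,\infty))\cap C^\infty((0,\infty))$, that $f(0)=0$,
that $f'$ and $f''$ are positive on $(0,\infty)$ and that, for some
$\Lambda\ge1$,
\begin{subequations}\label{H}
\begin{gather}
\alpha(\rho)\le\Lambda\quad\text{for }\rho>0;\\
\alpha(t)\le\Lambda\,\alpha(\rho)\quad\text{for }0<t\le2\rho .
\end{gather}
\end{subequations}
These conditions hold with $\Lambda=1$ for all the Lagrangians $\rho^p/p$,
$1<p\le2$. They also hold for $\rho+\rho^p/p$, $p>1$, and for the model of
\cite{CM}, in which $f'(\rho)=\sqrt{1+\rho^2}$.

We call $f$ \emph{regular} if moreover $\inf\alpha>0$. In that case a local
minimizer of $\cJ$ will be called a \emph{solution}. Solutions are of class $C^1$
by \cite{Li}, and smooth where $\na u\ne0$. The flux, set equal to zero at
critical points, is continuous. The point of our main result is that
$\inf\alpha$ does not enter the estimate.

\begin{thm}\label{main}
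Let $2\le N\le7$. There exist $\gamma\in(0,1)$ and $C$, depending only on $N$ and
$\Lambda$, such that, if $f$ is regular and satisfies \eqref{H}, the flux of every
solution in a ball $B_r$ satisfies
\begin{equation}\label{estimate}
\sup_{B_{r/2}}|\sigma|+r^\gamma\,[\sigma]_{C^{0,\gamma}(B_{r/2})}
\le C\fint_{B_r}|\sigma|\,dx .
\end{equation}
\end{thm}

It determines the dimensions in which the phenomenon found by Iwaniec and
Manfredi takes place.

\begin{thm}\label{smooth}
Let $1<p<2$.
\begin{enumerate}[(i)]
\item Let $2\le N\le7$ and let $\gamma=\gamma(N)$ be the exponent of Theorem
\ref{main} for $\Lambda=1$. Then every $p$-harmonic function $u$ is of class
$C^{k+1}$ for each integer $0\le k<\gamma/(p-1)$. Near its critical set $Z$ it
satisfies, locally, $|\na u|\le C\dist(\cdot,Z)^{\gamma/(p-1)}$.
\item Let $N\ge8$. Then there are $p$-harmonic functions $u_p$ in $B_1$ that are
not of class $C^4$. Their fluxes are bounded independently of $p$, but are not
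equicontinuous at the origin as $p\to1$.
\end{enumerate}
\end{thm}

In particular, for $N\le7$ and $1<p<1+\gamma$ all $p$-harmonic functions are
$C^2$. The order of growth $1/(p-1)$ is optimal by \cite{IM}. Our $\gamma$ comes from a
compactness argument and is not explicit.

Two further consequences are obtained by passing to the limit in
\eqref{estimate}. The first settles the problem of \cite{CM} for the
Lagrangians \eqref{H}.

\begin{cor}\label{stream}
Let $2\le N\le7$, let $f$ satisfy \eqref{H} with $f'(0)>0$, and let $u$ be a locally
Lipschitz local minimizer of $\cJ$. Then there is a divergence-free field
$\sigma\in C^{0,\gamma}_{\loc}(\Om)$ which is given by \eqref{flux} where
$\na u\ne0$ and satisfies $|\sigma|\le f'(0)$ on the critical set. If $N=2$ and $\Om$ is
simply connected, $u$ has therefore a stream function of class $C^{1,\gamma}_{\loc}(\Om)$.
\end{cor}

The second says that, up to dimension seven, a measurable calibration of
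codimension one can be replaced by a H\"older continuous one.

\begin{cor}\label{calib}
Let $2\le N\le7$, let $\Om$ be bounded and Lipschitz, and let $\sigma_0$ be a
measurable divergence-free field in $\Om$ with $|\sigma_0|\le1$. Then there is a
divergence-free field $\sigma\in C^{0,\gamma}_{\loc}(\Om)$ with $|\sigma|\le1$ and with the
same normal trace on $\pa\Om$ as $\sigma_0$.
\end{cor}

To prove Theorem \ref{main} we show that a flux which almost attains its maximum
modulus at an interior point is almost constant nearby. This rests on three facts.
\begin{enumerate}[(i)]
\item A level surface of $u$ close to such a point is almost area-minimizing,
and hence almost a hyperplane. Only here do we need $N\le7$.
\item High powers of $|\sigma|$ are almost superharmonic along the level
surfaces. This makes the maximum spread from one hyperplane to the whole space.
\item A flux that is close to a non-zero constant in measure is close to it
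everywhere.
\end{enumerate}

Several of the tools have precedents. The convergence of $p$-harmonic
functions to functions of least gradient was studied by Juutinen \cite{Ju}, and
the change of unknown used in (i) is a variant of that of R.~Moser \cite{Mo}.
The identity behind (ii) is of the type exploited in \cite{KZZ,DPZZ}.
Energy estimates that use ellipticity from one side only were obtained in the plane
by De Silva and Savin \cite{DS}. In (iii) we combine an estimate of that kind
with an average over directions, reminiscent of the kinetic formulation of
\cite{JP}. The final iteration on thinner and thinner sets follows the strategy
of \cite{ES}.

Section \ref{sec:est} contains the estimates needed for (ii) and (iii), which hold in
every dimension. Section \ref{sec:max} analyses the maximum points of
$|\sigma|$. The results stated above are proved in Section \ref{sec:crit}.

\section{Estimates without uniform ellipticity}\label{sec:est}

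In this section and in the next, $f$ is regular and satisfies \eqref{H}, and $u$
is a solution. Away from critical points we write
\[
\rho=|\na u|,\qquad \nu=\na u/\rho,\qquad P=I-\nu\otimes\nu ,
\]
and $\alpha$ stands for $\alpha(\rho)$.

\begin{lemma}\label{bochner}
Let $q\ge2$ and $0\le\chi\in C^2_c(\Om)$. Then
\[
\int|\sigma|^q\Big(P-\frac2q\,I\Big):\na^2\chi\,dx
\le\frac q4\int_{\{\chi>0\}}\alpha\,|\sigma|^q\,\frac{|P\na\chi|^2}{\chi}\,dx ,
\]
where the integrands are zero at critical points.
\end{lemma}

\begin{proof}
We first work where $\rho>0$. Set $H=\dv\nu$, $\kappa=\pa_\nu\nu=P\na\log\rho$,
$Y=\kappa-H\nu$, and let $A=P\,\na^2u\,P/\rho$. The equation reads
$H=-\alpha\,\pa_\nu\log\rho$, so that
\[
\na\log|\sigma|=\alpha\kappa-H\nu,\qquad
\dv Y=\tr\big((\na\nu)^2\big)-H^2=|A|^2-H^2 .
\]
For $\phi=|\sigma|^q$ and $\Theta=\phi\,(P-\frac2qI)$ we obtain
\begin{align}
\dv(\phi Y)&=\phi\,\big(|A|^2+(q-1)H^2+q\alpha|\kappa|^2\big),\label{b1}\\
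\dv\Theta&=-\phi Y+(q-2)\,\phi\,\alpha\kappa .\label{b2}
\end{align}

Let $\theta$ be a non-decreasing cut-off function that vanishes near $0$. Since
$Y\cdot\na\log\rho=|\kappa|^2+H^2/\alpha\ge0$, we have
$\dv(\theta(\rho)\phi Y)\ge\theta(\rho)\dv(\phi Y)$. We test this inequality with the
square of a cut-off function, use $\inf\alpha>0$, and let $\theta$ increase to $1$. We find that
$\phi|\na\nu|^2=\phi(|A|^2+|\kappa|^2)$ is locally integrable in $\Om$, and then that
\[
\int\phi\,Y\cdot\na\chi\le-q\int\chi\,\phi\,\alpha|\kappa|^2 .
\]
The matrix $\Theta$ is continuous, vanishes on the critical set, and satisfies
$|\na\Theta|\le C\phi|\na\nu|$ elsewhere. Hence $\Theta\in W^{1,1}_{\loc}$ and \eqref{b2}
holds in the sense of distributions. Therefore
\[
\int\Theta:\na^2\chi\le q\int\phi\,\alpha\,\big(|\kappa|\,|P\na\chi|-\chi|\kappa|^2\big),
\]
and Young's inequality concludes the proof.
\end{proof}

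We shall have to treat fluxes that take their values in a small spherical cap, and for
this we stretch the variables. Let $0<\de\le\sqrt2$ and
$S=\mathrm{diag}(1,\dots,1,1/\de)$. We set $y=(y',y_N)=Sx$ and define $U$ and $s=(s',s_N)$ by
\[
u(x)=\de\,U(y),\qquad \sigma(x)=\big(\de\,s'(y),\,1+\de^2s_N(y)\big).
\]
Thus $\na u=(\de\na'U,U_N)$, where subscripts of $U$ denote derivatives. We
regard $\rho$, $\nu$ and $\sigma$ also as functions of $y$, and put
\[
\beta(t)=f'(t)^{1/\de^2},\qquad a=\beta(\rho)=|\sigma|^{1/\de^2},\qquad
\eps=\alpha(1)/\de^2 .
\]
We say that $(f,u,\de)$ is \emph{normalized} in a set, with constant $M$, if
\[
f'(1)=1,\qquad \eps\le2\Lambda,\qquad\text{and}\qquad
|\sigma|\le1,\quad|s|\le M\quad\text{in that set}.
\]
This notion is invariant under the dilations $U\mapsto U(r\,\cdot)/r$. Until the
end of Section \ref{sec:max}, balls, derivatives and integrals refer to the variable $y$,
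and constants may depend on $N$, $\Lambda$ and $M$.

For a normalized triple we have $\rho\le1$ and
\begin{gather}
\dv s=0,\qquad 2s_N+\de^2s_N^2+|s'|^2\le0,\label{n1}\\
|\nu-e_N|\le C\de,\qquad \rho/C\le|\na U|\le C\rho,\label{n2}\\
\de^{-2}(1-|\sigma|)\le\min\{|s_N|,\ \log(1/a)\}.\label{n3}
\end{gather}
The first inequality in \eqref{n2} is trivial if $M\de^2\ge1/2$, and follows from
$\sigma_N\ge1/2$ otherwise; the others follow from $\na U=\rho\,(\nu'/\de,\nu_N)$.
By \eqref{H}, on each bounded interval
\begin{equation}\label{n4}
0<\frac{t\beta'(t)}{\beta(t)}=\frac{\alpha(t)}{\de^2}\le C\eps .
\end{equation}
Finally, where $\rho>0$ and for every $e\in\RN$,
\[
\pa_es=\cB\,\na U_e,\qquad
\cB=\frac{f'(\rho)}\rho\,S\,(P+\alpha\,\nu\otimes\nu)\,S .
\]
Since $|PS|\le C$ by \eqref{n2}, and $\nu\cdot S^{-1}e=\de U_e/\rho$, we have
\begin{equation}\label{n5}
|\cB|\le C\,\frac{f'(\rho)}\rho,\qquad
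\cB^{-1}e\cdot e\le\frac1{f'(\rho)}\Big(2\rho|e|^2+\frac{\de^2U_e^2}{\rho\,\alpha(\rho)}\Big).
\end{equation}
In particular, if $\eps$ is bounded away from zero, the equation
$\dv(\cB\na U_e)=0$ is uniformly elliptic where $\rho\ge1/2$.

The next lemma requires no lower bound on $\eps$. By a box we mean a product of
compact intervals, and we set $W_e=\beta\big((U_e)_+\big)$.

\begin{lemma}\label{degiorgi}
Let $0<c<c'$ and let $Q'$ be a box contained in the interior of a box $Q\subset\RN$.
There exists $\eta>0$, depending only on these data and on $N,\Lambda,M$, such that
the following holds for every triple normalized in $B_1$.
\begin{enumerate}[(i)]
\item If $|\{\min_{e\in Q}W_e<c'\}\cap B_1|\le\eta$, then $W_e\ge c$ in $B_{1/2}$ for all $e\in Q'$.
\item If $|\{\max_{e\in Q}W_e>c\}\cap B_1|\le\eta$, then $W_e\le c'$ in $B_{1/2}$ for all $e\in Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
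(i) For $i\ge0$ let
\[
Q_i=2^{-i}Q+(1-2^{-i})Q',\qquad c_i=c+2^{-i}(c'-c),\qquad r_i=\tfrac12+2^{-i-1},
\]
and let $m_i$ be the measure of $A_i=\{\min_{e\in Q_i}W_e<c_i\}\cap B_{r_i}$. Let $\zeta$ be a
standard cut-off function between $B_{r_{i+1}}$ and $B_{r_i}$. Let $\Psi$ be smooth and
monotone, equal to $1$ below $c_{i+1}$ and to $0$ above $c_i$, with $|\Psi'|\le C2^i$. For
$e\in Q_i$ the function $\psi_e=\Psi(W_e)$ is constant near the critical set, hence
smooth, and $\zeta\psi_e$ vanishes outside $A_i$.

Where $\Psi'(W_e)\ne0$ we have $c<\beta(U_e)<c'$ and $0<U_e\le C\rho$. By \eqref{H} this gives
$f'(\rho)\ge1/C$ and $\alpha(U_e)\le C\alpha(\rho)$. The inequality
$U_{ee}^2\le(\cB^{-1}e\cdot e)(\cB\na U_e\cdot\na U_e)$, together with \eqref{n4} and \eqref{n5}, then yields
\[
(\pa_eW_e)^2\le C\,\omega_e\ \pa_es\cdot\na W_e,\qquad\omega_e=1+\rho\,\beta'(U_e).
\]
Consequently $\int\zeta|\pa_e\psi_e|\le C(I_eJ_e)^{1/2}$, where
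\[
I_e=\int\zeta^2|\Psi'(W_e)|\,\pa_es\cdot\na W_e,\qquad
J_e=\int_{A_i}|\Psi'(W_e)|\,\omega_e .
\]
We test the equation $\dv\pa_es=0$ with $\zeta^2\psi_e$ and, in the term that contains
$\na\zeta$, we move the derivative off $s$. Since $|s|\le M$,
\[
I_e=\Big|\int s\cdot\pa_e\big(\psi_e\na\zeta^2\big)\Big|
\le C4^im_i+C2^i(I_eJ_e)^{1/2}.
\]
It follows that $\int|\pa_e(\zeta\psi_e)|\le C2^i(m_i+J_e)$.

The weight $\omega_e$ need not be uniformly bounded, but its average in $e$ is.
Indeed, fix $y$ and integrate in $e$ along the lines parallel to $\na U(y)$. By
\eqref{n2} and the monotonicity of $\Psi\circ\beta$,
\[
\int_Q\rho\,\beta'(U_e)\,|\Psi'(W_e)|\,de\le C\,\frac{\rho}{|\na U|}\le C .
\]
We have proved that
\begin{equation}\label{average}
\int_{Q_i}\int|\pa_e(\zeta\psi_e)|\,dy\,de\le C4^im_i .
\end{equation}

At each vertex of $Q_{i+1}$ consider a cube $K\subset Q_i$, of side $2^{-i}/C$, made of vectors
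that lie beyond that vertex in every coordinate. Since $e\mapsto U_e(y)$ is linear, for
each $y\in A_{i+1}$ one of these $2^N$ cubes has the property that $\zeta\psi_e(y)=1$ for all
$e\in K$. Let $G$ be the set of the points $y$ that have this property for a given $K$.

By \eqref{average}, we have $\int|\pa_e(\zeta\psi_e)|\le C^{i+1}m_i$ for all $e$ in a subset of $K$
of measure $|K|/2$. This subset contains a vector at distance at least $|K|/C$ from any
given hyperplane. So we can choose in it, one after the other, vectors $e^1,\dots,e^N$ whose
determinant $D$ satisfies $|D|\ge C^{-i-1}$. The Loomis--Whitney inequality in this basis gives
\[
|G|^{N-1}\le\frac1{|D|}\prod_{k=1}^N\int|\pa_{e^k}(\zeta\psi_{e^k})| .
\]
Summing over the cubes, we arrive at
\begin{equation}\label{recursion}
m_{i+1}\le C^{i+1}m_i^{N/(N-1)} .
\end{equation}
Hence $m_i\to0$ if $m_0$ is small. The open set $\{\min_{e\in Q'}W_e<c\}\cap B_{1/2}$ lies in
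every $A_i$, so it is empty.

(ii) The same argument applies to $A_i=\{\max_{e\in Q_i}W_e>c_i\}\cap B_{r_i}$, with
$c_i=c'-2^{-i}(c'-c)$ and $\Psi$ increasing from $0$ at $c_i$ to $1$ at $c_{i+1}$.
\end{proof}

\begin{cor}\label{epsreg}
There exists $\eta_0=\eta_0(N,\Lambda,M)>0$ such that, if a triple is normalized in $B_r$ and
$\fint_{B_r}|s_N|\le\eta_0$, then $|s_N|\le1/4$ in $B_{r/2}$.
\end{cor}

\begin{proof}
We may take $r=1$. For $l$ large let
\[
Q'=[-l,l]^{N-1}\times\{1\},\qquad Q=[-2l,2l]^{N-1}\times[1-1/l,1+1/l].
\]
Where $|s_N|\le t\le1/4$ we have $a\ge e^{-2t}$ and, by \eqref{n1},
$|\na U/\rho-e_N|\le C\sqrt t$. If $t=t(l)$ is small, at these points
$U_e\ge(1-2/l)\rho$ for all $e\in Q$. By \eqref{n4} we get $W_e\ge1-C_0/l$ there, with $C_0$
independent of $l$. The remaining points have measure at most $|B_1|\eta_0/t$.

Thus, if $\eta_0$ is small, Lemma \ref{degiorgi}(i) gives $W_e\ge c=1-2C_0/l>0$ in $B_{1/2}$ for all
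$e\in Q'$. This implies $a\ge\beta(U_N)\ge c$ and $U_N>l|\na'U|$. Hence $\nu_N>0$,
$|\nu'|\le\de/l$, and by \eqref{n3}
\[
|s_N|\le\de^{-2}(1-|\sigma|)+\de^{-2}(1-\nu_N)\le\log(1/c)+l^{-2}.
\]
It suffices to fix $l$ so that the last quantity is at most $1/4$.
\end{proof}

\section{Maximum points of the flux and calibrations}\label{sec:max}

Throughout this section $N\le7$. This enters through the following classical result
(\cite{Si}; see \cite[Ch.~17]{Gi}).

\begin{externalTheorem}\label{simons}
Let $N\le7$ and let $E\subset\RN$ minimize the perimeter with respect to compact
perturbations. Then, up to a null set, $E$ is empty, $\RN$, or a half-space.
\end{externalTheorem}

An \emph{extremal sequence} is a sequence of triples $(f_j,u_j,\de_j)$, normalized in
$B_{R_j}$ with the same constants $\Lambda$ and $M$, such that
\[
R_j\to\infty,\qquad a_j(0)\to1,\qquad\de_j\to\de,\qquad\eps_j\to\eps,\qquad
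s_j\to s\ \text{ weakly* on bounded sets}.
\]
We pass to subsequences without further notice. The limits $\de$ and $\eps$ may be zero.
The field $s$ is bounded and satisfies \eqref{n1} in $\RN$. Since the last components of the
$s_j$ are non-positive, their absolute values converge weakly* to $|s_N|$. We also define
\[
a^*(y)=\limsup_{j\to\infty,\ z\to y}a_j(z)\le1 .
\]

The support function of the convex set described by the inequality in \eqref{n1} is
\[
\Phi_\de(\xi)=\de^{-2}\Big(\sqrt{\de^2|\xi'|^2+\xi_N^2}-\xi_N\Big)\qquad\text{if }\de>0 .
\]
As $\de\downarrow0$ it increases to $\Phi_0$, which equals $|\xi'|^2/(2\xi_N)$ for $\xi_N>0$.
By mollification, every $\psi\in BV_{\loc}(\RN)$ satisfies
\begin{equation}\label{cal}
-\int\psi\,s\cdot\na\zeta\le\int\zeta\,\Phi_\de(D\psi)\qquad\text{for all }0\le\zeta\in C_c^\infty(\RN).
\end{equation}
We say that $\psi$ is \emph{calibrated} if equality always holds in \eqref{cal} and, in the case
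$\de=0$, also $|D'\psi|\le C\,D_N\psi$ for some $C$. A set is calibrated if its characteristic
function is. We put
\[
T=\big\{t\in\R:\ \{y_N>t\}\text{ is calibrated}\big\},
\]
and denote by $B'_L$ the ball of radius $L$ in $\R^{N-1}$.

\begin{lemma}\label{sets}
For every extremal sequence the following assertions hold.
\begin{enumerate}[(i)]
\item If $\psi$ is calibrated then, for almost every $t$, the set $\{\psi>t\}$ is empty, $\RN$,
or a calibrated half-space, up to a null set.
\item Let $\psi_j$ be a non-decreasing Lipschitz function of $U_j$. Suppose that, in
$L^1_{\loc}$, $\psi_j\to\psi$, the gradients $\na\psi_j$ are bounded, and
$\de_j^{-2}(1-|\sigma_j|)|\na\psi_j|\to0$. Then $\psi$ is calibrated.
\item The set $T$ is closed, and $t_0\in T$ if and only if
\begin{equation}\label{quadratic}
\fint_{B'_L}|s_N(y',t)|\,dy'\le C\,\frac{(t-t_0)^2}{L^2}\qquad\text{for all $L>0$ and a.e.\ $t$},
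\end{equation}
where $C=C(N)$. If $T\ne\emptyset$, every calibrated half-space is of the form $\{y_N>t\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the coarea formula and \eqref{cal}, almost every superlevel set $E$ is calibrated. Let $E'$
be a compact perturbation of $E$. Taking in \eqref{cal} a function $\zeta$ equal to $1$ near
$E\triangle E'$, we see that $E$ minimizes $\int\Phi_\de(D1_E)$.

If $\de>0$, this functional is a multiple of the perimeter in the variable $x$, up to a null
Lagrangian, and Theorem \ref{simons} applies. If $\de=0$ and $E$ is not trivial, $E$ is the
epigraph of a globally Lipschitz function that minimizes the Dirichlet integral. Such a
function is affine by Liouville's theorem.

(ii) Since $\na\psi_j$ is a non-negative multiple of $\na U_j$,
\[
\Phi_{\de_j}(\na\psi_j)-s_j\cdot\na\psi_j
=\de_j^{-2}(1-|\sigma_j|)\,\big|(\de_j\na'\psi_j,\pa_N\psi_j)\big| .
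\]
For $\de'>\de$ we have $\Phi_{\de'}\le\Phi_{\de_j}$ for large $j$. By lower semicontinuity,
$\int\zeta\,\Phi_{\de'}(D\psi)\le-\int\psi\,s\cdot\na\zeta$, and we let $\de'\downarrow\de$. When $\de=0$, the
inequality $|D'\psi|\le CD_N\psi$ follows from \eqref{n2}.

(iii) For $\zeta\in C_c^\infty(\R^{N-1})$, the function $m(t)=\int\zeta^2|s_N(y',t)|\,dy'$ has a
Lipschitz representative and, by \eqref{n1},
\[
|m'(t)|=\Big|\int s'\cdot\na'\zeta^2\,dy'\Big|\le2\sqrt{2m(t)}\ \|\na'\zeta\|_{L^2}.
\]
As $\Phi_\de(e_N)=0$, we have $t_0\in T$ exactly when $m(t_0)=0$ for all $\zeta$. This proves that $T$
is closed, and gives \eqref{quadratic}.

Let $t_0\in T$ and let $E$ be a calibrated half-space. If $\pa E$ were not horizontal, the wedge
$E\cap\{y_N>t_0\}$ would be calibrated: equality in \eqref{cal} holds locally away from its edge, and
the edge has codimension two. This contradicts (i). If $E=\{y_N<t\}$, then $\de>0$ and $s_N$
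has trace $-2/\de^2$ on $\pa E$, which contradicts \eqref{quadratic} for large $L$.
\end{proof}

We call \emph{admissible} a sequence of rotations $O_j$ of the variable $x$ such that
$|O_j-I|\le C\de_j$. The matrices $L_j=S_jO_jS_j^{-1}$, their inverses, and the vectors
$\bar s_j=\de_j^{-1}S_j(O_je_N-e_N)$ are then bounded. If $u_j$ is replaced by $u_j\circ O_j$, the field
$s_j$ is replaced by $L_j^{-1}(s_j\circ L_j-\bar s_j)$. So we obtain another extremal sequence,
possibly with a larger $M$.

We shall use this in two ways. First, by \eqref{n2}, we can arrange that $\nu_j(0)=e_N$. Secondly,
suppose that $\{y\cdot n>t\}$ is calibrated. We can then choose $O_je_N$ in the direction of
$(\de_jn',n_N)$. In this case $L_j^{-T}e_N$ is a positive multiple of $n$ and
$\bar s_j\cdot n=\Phi_{\de_j}(n)$. Since $s\cdot n$ has trace $\Phi_\de(n)$ on $\{y\cdot n=t\}$, the new
sequence has $T\ne\emptyset$.

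\begin{lemma}\label{planes}
Suppose either that $\eps>0$ and $\nu_j(0)=e_N$, with $y_0\in\RN$ arbitrary, or that $\eps=0$ and
$a^*(y_0)=1$. Then every neighborhood of $y_0$ meets the boundary of a calibrated half-space.
\end{lemma}

\begin{proof}
Let $\eps>0$. Since $t\beta_j'/\beta_j\ge\eps_j/\Lambda$ on $[1/2,1]$, we have
$\pa_NU_j(0)=\rho_j(0)\to1$. By \eqref{n5}, the functions $\min\{1-\pa_NU_j,1/2\}$ are non-negative
supersolutions of uniformly elliptic equations in divergence form; we may take the identity as
coefficient matrix where $\pa_NU_j\le1/2$. The weak Harnack inequality
\cite[Thm.~8.18]{GT} shows that $\pa_NU_j\to1$ in $L^1_{\loc}$, and therefore $a_j\to1$ locally in
measure.

The equi-Lipschitz functions $U_j-U_j(0)$ converge to some $\psi$ with $\pa_N\psi=1$. It
is calibrated by \eqref{n3} and Lemma \ref{sets}(ii), and Lemma \ref{sets}(i) gives the conclusion.

Now let $\eps=0$, and let $y_j\to y_0$ with $a_j(y_j)\to1$. Fix $r>0$. In the rest of the proof balls
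are centered at $y_0$ and constants may depend on $r$. The field $X_j=(\de_j\sigma_j',\sigma_{j,N})$ is
bounded and divergence-free in the variable $y$, and $X_j\cdot\na U_j=\rho_jf_j'(\rho_j)$.

We first claim that
\begin{equation}\label{oscillation}
\liminf_{j\to\infty}\beta_j\big(\tfrac12\osc_{B_r}U_j\big)\ge1 .
\end{equation}
By \eqref{n4}, multiplying a bounded argument of $\beta_j$ by a fixed constant changes the value by a
factor $1+o(1)$. Fix $c\in(0,1)$. Lemma \ref{degiorgi}(ii), with $Q'=[-1,1]^N$, $Q=[-2,2]^N$ and two levels
between $c$ and $1$, shows that $|\{a_j>c\}\cap B_{r/2}|$ is bounded away from zero for large $j$. Testing
$\dv X_j=0$ with $U_j-U_j(y_0)$ times a cut-off function, we get
\[
\beta_j^{-1}(c)\le C_c\int_{B_{r/2}}\rho_jf_j'(\rho_j)\le C_c\osc_{B_r}U_j .
\]
Hence the lower limit in \eqref{oscillation} is at least $c$, and the claim follows.

Let $t_j$ be a median of $U_j$ in $B_r$. By \eqref{oscillation} we can choose signs, and numbers $d_j\to0$
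with $\eps_j/d_j\to0$, such that
\[
v_j=\big(\pm(U_j-t_j)\big)_+,\qquad V_j=\beta_j(v_j)\qquad\text{satisfy}\qquad\sup_{B_r}V_j>1-d_j .
\]
Where $0<V_j<1$, according as $\rho_j\ge v_j$ or $\rho_j<v_j$, we have by \eqref{n2} and \eqref{n4}
\begin{equation}\label{either}
a_j\ge V_j\qquad\text{or}\qquad|\na V_j|\le C\eps_j .
\end{equation}
For $1/2\le c<c'<1$ let $\psi=\min\{1,(V_j-c)_+/(c'-c)\}$. The function $X_j\cdot\na\psi$ has constant
sign, and its modulus is at least $|\na\psi|/C$ where $a_j\ge1/2$. Thus \eqref{either} gives, for every
cut-off function $\zeta$,
\begin{equation}\label{bv}
\int\zeta|\na\psi|\le C\int\psi|\na\zeta|+\frac{C\eps_j}{c'-c}\,|\{V_j>c\}\cap\spt\zeta| .
\end{equation}

Let $m_i$ be the measure of $\{V_j>1-d_j-2^{-i}d_j\}\cap B_{r+2^{-i}r}$. By \eqref{bv} and Sobolev's
inequality these numbers satisfy \eqref{recursion}, with $C$ independent of $j$. They do not tend to
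zero, because $\sup_{B_r}V_j>1-d_j$. Hence $m_0$ is bounded below independently of $j$.

Finally, let $\psi_j$ be the function $\psi$ with $c=1-3d_j$ and $c'=1-2d_j$. It equals $0$ on at least half of
$B_r$, and $1$ on a subset of $B_{2r}$ of measure $m_0$. By \eqref{bv} the sequence $\psi_j$ is bounded in
$BV_{\loc}$, so it has a limit, which is not constant in $B_{2r}$. By \eqref{n3} and \eqref{either},
\[
\de_j^{-2}(1-|\sigma_j|)\,|\na\psi_j|\le Cd_j|\na\psi_j|+C\eps_j/d_j\to0\quad\text{in }L^1_{\loc}.
\]
Lemma \ref{sets}, applied to $\psi_j$ or to $1-\psi_j$ according to the sign, provides a calibrated
half-space whose boundary meets $B_{2r}$.
\end{proof}

Lemmas \ref{sets} and \ref{planes} show that, after admissible rotations, $0\in T$. They also show
that $T=\R$ if $\eps>0$, and that
\begin{equation}\label{maximal}
a^*(y)=1\quad\Longrightarrow\quad y_N\in T,\qquad\text{whenever $\eps=0$ and $T\ne\emptyset$}.
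\end{equation}
Estimate \eqref{quadratic} makes $s_N$ small only in thin slabs, while Corollary \ref{epsreg} requires a
ball. We fill this gap by means of Lemma \ref{bochner}.

\begin{lemma}\label{spread}
Suppose that $\eps=0$ and $0\in T$. Then:
\begin{enumerate}[(i)]
\item $T$ is an interval;
\item there exist $\vartheta>0$ and points $z_k$ such that $|z_k|\to\infty$, $z_k\cdot e_N\ge\vartheta|z_k|$ and
$a^*(z_k)\to1$; the same holds with $-e_N$ in place of $e_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell\ge4$ be an integer. Let $\phi$ and $\cG$ be weak* limits of $a_j^\ell$ and $a_j^\ell\,S_jP_jS_j$. The
matrix $S_jP_jS_j$ is bounded and positive semidefinite. Its last diagonal entry is $|\nu_j'|^2/\de_j^2$,
and its upper left block is $I'-\nu_j'\otimes\nu_j'$, where $I'$ is the identity of $\R^{N-1}$. Moreover
$a_j^\ell\le|\sigma_j|^2$ and $1-a_j^\ell\le\ell\,\de_j^{-2}(1-|\sigma_j|)$. Denoting by $\cG'$ the upper left block of
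$\cG$, we deduce from \eqref{n1} and \eqref{n3} that
\begin{equation}\label{limits}
\begin{gathered}
0\le\cG\le C\phi\,I,\qquad|\cG'-\phi I'|\le2\,\cG_{NN},\qquad\cG_{NN}\le2|s_N|,\\
1-\ell\,|s_N|\le\phi\le(a^*)^\ell .
\end{gathered}
\end{equation}
All constants in this proof are independent of $\ell$.

We write Lemma \ref{bochner} in the variable $y$, with $q=\ell/\de_j^2$. Its right-hand side tends to
zero, because $\alpha_j(\rho_j)/\de_j^2\le\Lambda\eps_j$ and $|\na\chi|^2/\chi$ is bounded. With
$D=\mathrm{diag}(\de^2,\dots,\de^2,1)$ we obtain
\begin{equation}\label{super}
\int_\Sigma\Big(\cG+\frac2\ell\,(1-\phi)\,D\Big):\na^2\chi\le0\qquad\text{for all }0\le\chi\in C_c^2(\RN),
\end{equation}
where $\Sigma=\RN$; we have added the term $\frac2\ell\int D:\na^2\chi=0$.

Inequality \eqref{super} remains true if $\Sigma$ is a horizontal slab or half-space bounded by planes
whose heights belong to $T$. To see this, multiply $\chi$ by a function of $y_N$ that passes from $0$ to $1$
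within distance $h$ from $\pa\Sigma$. By \eqref{limits}, the last diagonal entry of the matrix in
\eqref{super} is at most $4|s_N|$, and the other entries of its last row are bounded by $C|s_N|^{1/2}$. By
\eqref{quadratic}, the terms that contain derivatives of the new factor are $O(h)$.

(i) Otherwise $T$ has a bounded complementary interval, and let $\Sigma$ be the corresponding slab. We allow
the constants to depend on its width $b$. For a non-negative $\chi=\chi(y')$ with compact support in
$\R^{N-1}$, \eqref{limits} and \eqref{super} give
\[
\int_\Sigma\phi\,\Delta'\chi\le C\int_\Sigma|s_N|\,|\na^2\chi| .
\]
Let $k\in C_c^\infty(B'_1)$ be radial, non-negative and of integral one. Set $k_L=L^{1-N}k(\cdot/L)$ and
$\mu(L)=b^{-1}\int_\Sigma\phi(y)\,k_L(y')\,dy$. The integral of $k_2-k_1$ over $B'_r$ is non-positive for all $r$, and
zero for $r\ge2$. Hence $k_2-k_1=\Delta'\chi_1$ for a smooth radial $\chi_1\ge0$ supported in $B_2'$. Choosing
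$\chi=L^{3-N}\chi_1(\cdot/L)$ and using \eqref{quadratic}, we find
\[
\mu(2L)-\mu(L)\le CL^{-2}.
\]
By \eqref{limits} and \eqref{quadratic}, $\mu(L)\to1$ as $L\to\infty$. Therefore $\mu(L)\ge1-CL^{-2}$ for all $L$
and $\ell$. On the other hand, $a^*<1$ in the open slab by \eqref{maximal}, so $\mu(L)\to0$ as $\ell\to\infty$ for
each fixed $L$. This is a contradiction.

(ii) We treat the upper half-space $\Sigma=\{y_N>0\}$; the other case is the same. If the assertion fails, the
upper limit of $a^*$ at infinity is less than $1$ in each cone $K_k=\{y_N\ge|y|/k\}$. We can then choose
$\ell_k\to\infty$ so that the corresponding function $\phi_k$ satisfies $\phi_k\le1/\ell_k$ in $K_k$, outside a
bounded set. Put
\[
\mu_k(L)=L^{-N}\int_{\Sigma\cap B_L}\phi_k,\qquad\bar\mu_k=\limsup_{L\to\infty}\mu_k(L).
\]
By \eqref{limits} and \eqref{quadratic}, the average of $\phi_k$ on $B'_{L/2}\times(0,cL/\sqrt{\ell_k})$ is at least
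$1/2$ if $c=c(N)$ is small. Hence
\begin{equation}\label{mass}
\ell_k\,\bar\mu_k\ge\sqrt{\ell_k}/C\to\infty .
\end{equation}
Choose $L_k$ such that $\mu_k(L_k)\ge\bar\mu_k/2$, and so large that $\mu_k(L)\le2\bar\mu_k$ for $L\ge L_k/k$
and $\phi_k\le1/\ell_k$ in $K_k\setminus B_{L_k/k}$. Along a subsequence, the measures
\[
\bar\mu_k^{-1}\phi_k(L_ky)\,1_\Sigma\,dy\qquad\text{and}\qquad\bar\mu_k^{-1}\cG_k(L_ky)\,1_\Sigma\,dy
\]
converge to measures $m$ and $\Gamma$, and
\begin{equation}\label{growth}
m(\overline B_1)\ge1/2,\qquad m(B_r)\le2r^N\quad\text{for all }r>0 .
\end{equation}

By \eqref{mass}, both $m$ and $\Gamma$ are carried by $\{y_N=0\}$, and \eqref{super} becomes
$\int\na^2\chi:d\Gamma\le0$. The choice $\chi=y_N^2\zeta$, with $\zeta\ge0$, shows that $\Gamma_{NN}=0$. By \eqref{limits},
$\Gamma$ then reduces to its upper left block, which is $mI'$. Thus $m$ is a non-negative superharmonic
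distribution on $\R^{N-1}$, and $r^{1-N}m(B_r)$ is non-increasing. This quantity tends to zero as $r\to0$ by
\eqref{growth}. So $m=0$, against \eqref{growth}.
\end{proof}

\begin{thm}\label{liouville}
After admissible rotations, the limit of an extremal sequence satisfies
\[
\liminf_{r\to\infty}\fint_{B_r}|s_N|=0 .
\]
\end{thm}

\begin{proof}
If $\eps>0$, then $T=\R$ and $s=0$. Let then $\eps=0$ and $0\in T$.

Call \emph{blow-down} of $s$ any weak* limit of $s(r_k\,\cdot)$ with $r_k\to\infty$. The set of blow-downs is
closed under dilations and weak* limits, and its elements satisfy \eqref{quadratic} with $t_0=0$. Each of them
is in turn the limit of an extremal sequence with $\eps=0$: it is enough to dilate $u_{j_k}$ by the factor
$r_k$, with any sufficiently large indices $j_k$.

Take $r_k=|z_k|$, with $z_k$ as in Lemma \ref{spread}(ii). We can choose $j_k$ so that
$a_{j_k}\ge a^*(z_k)-1/k$ at some point within distance $1$ from $z_k$. For the new sequence, $a^*=1$ at a limit
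point of $z_k/|z_k|$. By \eqref{maximal} and Lemma \ref{spread}(i), its set $T$ contains $[0,\vartheta]$. So this
blow-down vanishes for $0<y_N<\vartheta$. By dilating it and passing to the limit, we get a blow-down that
vanishes for $y_N>0$.

We repeat the argument for this field on the lower side. We obtain a blow-down of $s$ that vanishes for
$y_N>-\vartheta'$, with $\vartheta'>0$, and then one that vanishes identically. Since $s_N\le0$, this is the assertion.
\end{proof}

\section{H\"older estimates, critical points and stream functions}\label{sec:crit}

We return to the variable $x$. For a unit vector $n$ we set
\[
\cE(r,\de,n)=\big\{x:\ |x-(x\cdot n)n|^2+\de^{-2}(x\cdot n)^2<r^2\big\}.
\]

\begin{prop}\label{alternative}
Let $N\le7$. There exists $\theta=\theta(N,\Lambda)\in(0,1/4)$ with the following property. Let $f$ be regular and
satisfy \eqref{H}, let $\lambda=f'(\rho_0)>0$, and let $0<\de\le\sqrt2$ be such that $\alpha(\rho_0)\le2\Lambda\de^2$. Suppose
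that the flux of a solution satisfies
\begin{equation}\label{cap}
|\sigma|\le\lambda,\qquad\sigma\cdot n\ge\lambda(1-\de^2)\qquad\text{in }\cE(r,\de,n).
\end{equation}
Then, throughout $\cE(\theta r,\de,n)$, either
\begin{enumerate}[(a)]
\item $|\sigma|\le\lambda(1-\theta\de^2)$, or
\item $\sigma\cdot n'\ge\lambda(1-\de^2/4)$ for some fixed unit vector $n'$.
\end{enumerate}
\end{prop}

\begin{proof}
Replacing $u$ by $u/\rho_0$ and $f$ by $f(\rho_0\,\cdot)/(\lambda\rho_0)$, we may assume that $\lambda=\rho_0=1$. We may also
assume that $n=e_N$. Then \eqref{cap} implies that the triple is normalized with $M=2$.

Suppose that there is a counterexample for each $\theta=1/j$, and dilate it so that $r=\sqrt j$. Since (a) fails,
$a_j\to1$ at some points of $\{|y|<1/\sqrt j\}$. Taking these points as origins, we obtain an extremal sequence.
By Theorem \ref{liouville}, after admissible rotations there is a fixed $R$ such that the average of $|s_{j,N}|$ on
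$\{|y|<R\}$ is less than $\eta_0$ for large $j$. By Corollary \ref{epsreg}, $|s_{j,N}|\le1/4$ on $\{|y|<R/2\}$. For large
$j$ this set contains the image of the original small ellipsoid. Hence (b) holds with $n'=O_je_N$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $|\sigma|\le1$ and $\sigma\cdot n_0\ge1/2$ in $B_1$, for a unit vector $n_0$. We claim that
\begin{equation}\label{pointwise}
|\sigma(x)-\sigma(0)|\le C|x|^\gamma\qquad\text{in }B_1 .
\end{equation}
Set $r_i=(\theta/5)^i$ and $\de_i^2=\frac12(1-\theta/2)^i$. Assume that \eqref{cap} holds with $r_i$, $\de_i$, a vector $n_i$ and a
number $\lambda_i=f'(\rho_i)\le1$, as it does for $i=0$. Then
\begin{equation}\label{osci}
|\sigma(x)-\sigma(0)|\le3\de_i\qquad\text{for }|x|<r_i\de_i .
\end{equation}

If $\alpha(\rho_i)\le2\Lambda\de_i^2$, we apply Proposition \ref{alternative}. In case (a) we take $n_{i+1}=n_i$ and
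$\lambda_{i+1}=\lambda_i(1-\theta\de_i^2)$, and observe that
\[
1-\frac{1-\de_i^2}{1-\theta\de_i^2}\le\de_i^2\,\frac{1-\theta}{1-\theta/2}\le\de_{i+1}^2 .
\]
In case (b) we take $n_{i+1}=n'$ and $\lambda_{i+1}=\lambda_i$. Then $|n_{i+1}-n_i|\le3\de_i$, so that
$\cE(r_{i+1},\de_{i+1},n_{i+1})\subset\cE(\theta r_i,\de_i,n_i)$. In both cases \eqref{cap} holds at step $i+1$. If the process
never stops, \eqref{osci} gives \eqref{pointwise}.

Suppose instead that $\alpha(\rho_i)>2\Lambda\de_i^2$ at some step. By \eqref{H},
\[
\log\frac{f'(\rho_i/2)}{f'(\rho_i)}\le-\frac{\alpha(\rho_i)}\Lambda\log2<-2\de_i^2\log2\le\log(1-\de_i^2),
\]
so $\rho_i/2\le|\na u|\le\rho_i$ in $B_{r_i\de_i}$. We rescale so that $\lambda_i=\rho_i=1$ and $n_i=e_N$, and stretch the
variables with $\de^2=\alpha(1)/(2\Lambda)\in(\de_i^2,1/2]$. The triple is normalized in $\{|y|<r_i\de_i\}$, with
$\eps=2\Lambda$. By \eqref{n2} and \eqref{n5}, the derivatives of $U$ are bounded solutions of a uniformly elliptic
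equation. The De Giorgi--Nash theorem yields, for some $\gamma_0=\gamma_0(N,\Lambda)>0$,
\[
|\sigma(x)-\sigma(0)|\le C\big(|x|/(r_i\de_i^2)\big)^{\gamma_0}.
\]
Since $r_i\de_i^2$ is bounded below by a fixed power of $\de_i$, this and \eqref{osci} again give \eqref{pointwise}.

Now suppose only that $|\sigma|\le1$ in $B_1$. Whenever $|\sigma|\le\lambda$ in $B_r$, Proposition \ref{alternative} applies
with $\de=\sqrt2$ in $\cE(r/2,\sqrt2,e_N)$. So either $|\sigma|\le(1-2\theta)\lambda$ or $\sigma\cdot n'\ge\lambda/2$ in $B_{\theta r/2}$.
We iterate as long as the first case occurs, and use the previous step, suitably rescaled, as soon as the second
does. This proves \eqref{pointwise} in general, with a smaller $\gamma$. By scaling and translation,
\[
r^\gamma[\sigma]_{C^{0,\gamma}(B_{r/2})}\le C\sup_{B_r}|\sigma|
\]
for every ball in the domain.

It remains to bound the supremum. Let $B$ be a ball with closure in the domain, let $d=\dist(\cdot,\pa B)$, and let
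$x_0$ maximize $d^N|\sigma|$ in $B$. Then $|\sigma|\le2^N|\sigma(x_0)|$ within distance $d(x_0)/2$ from $x_0$. By the last
estimate, $|\sigma|\ge|\sigma(x_0)|/2$ within distance $d(x_0)/C$. Hence $d^N|\sigma|\le C\int_B|\sigma|$ in $B$, and
\eqref{estimate} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
(i) We work in a compact subdomain and allow the constants to depend on $u$, $p$ and $k$. Theorem \ref{main} gives
$|\sigma|\le C\dist(\cdot,Z)^\gamma$, which is the stated bound for $|\na u|=|\sigma|^{1/(p-1)}$.

We pass to higher derivatives by an intrinsic rescaling, as in \cite{NT}. Let $x_0\notin Z$ and $\lambda=|\sigma(x_0)|$. In
the ball with center $x_0$ and radius $r=\lambda^{1/\gamma}/C$ we have $|\sigma-\sigma(x_0)|\le\lambda/2$. So the $p$-harmonic
function
\[
x\mapsto\frac{u(x_0+rx)-u(x_0)}{r\,|\na u(x_0)|}
\]
has in $B_1$ a gradient that is bounded in $C^{0,\gamma}$ and bounded away from zero. For $0\le l\le k$, the Schauder
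estimates give
\[
|\na^{l+1}u(x_0)|\le C\lambda^{\frac1{p-1}-\frac l\gamma}\le C\dist(x_0,Z)^{\frac\gamma{p-1}-l}.
\]
The last exponent is positive for $l=k$, and greater than $1$ for $l<k$. By induction on $l$, the derivatives
$\na^{l+1}u$ exist and vanish on $Z$, and are continuous.

(ii) It suffices to consider $N=8$. We use the function by which De Philippis and Paolini \cite{DP} proved the
minimality of Simons' cone. Let $r$ and $t$ be the moduli of the two components of $x\in\R^4\times\R^4$, and let
$w=r^4-t^4$. For $x\ne0$ a direct computation gives
\begin{equation}\label{cone}
\Delta w+(p-2)\,\frac{\na^2w\,\na w\cdot\na w}{|\na w|^2}
=12\,\frac{(r^2-t^2)^2(r^4-t^4)+(p-1)(r^8-t^8)}{r^6+t^6}.
\end{equation}
Hence $w$ is $p$-subharmonic in $\{r>t\}$.

Let $u_p$ be the $p$-harmonic function in $B_1$ with boundary values $w$. These satisfy a bounded slope condition,
so $|\na u_p|$ is bounded independently of $p$. By uniqueness, $u_p$ depends only on $r$ and $t$, and changes sign
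when they are exchanged. Thus $\na u_p(0)=0$, $u_p=0$ on $\{r=t\}$ and, by comparison, $u_p\ge w$ in $\{r>t\}$. It
follows that the flux $\sigma_p$ satisfies
\[
\sigma_p(0)=0,\qquad\sup_{B_R}|\sigma_p|\ge R^{3(p-1)}\quad\text{for }0<R<1,
\]
which excludes equicontinuity as $p\to1$.

If $u_p$ were $C^4$ near the origin, its first non-zero Taylor polynomial would have degree at most $4$. By symmetry
it would be a multiple of $r^2-t^2$ or of $w$. It would also be $p$-harmonic, being a limit of rescalings of $u_p$. But
$r^2-t^2$ is $p$-harmonic only for $p=2$, and $w$ is excluded by \eqref{cone}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stream}]
Define $f_m$ by $f_m(0)=0$ and $f_m'(\rho)=\rho^{1/m}f'(\rho)$. Then $\alpha_m=\alpha+1/m$, so $f_m$ is regular and satisfies
\eqref{H} with $\Lambda+1$ in place of $\Lambda$. Moreover $f_m\to f$ locally uniformly, and
\[
f_m\ge f-f'(1)/m,\qquad f_m'\le f'(1)+(\Lambda+2)f_m .
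\]
Write $F(\xi)=f(|\xi|)$ and $F_m(\xi)=f_m(|\xi|)$. For a smooth $\Om'\Subset\Om$, let $u_m$ minimize the integral of $F_m$
in $\Om'$ with boundary values $u$, and let $\sigma_m$ be its flux. Comparison with $u$ bounds the energies, and hence
bounds $\sigma_m$ in $L^1(\Om')$. By Theorem \ref{main}, a subsequence converges locally uniformly to a
divergence-free field $\sigma$ that satisfies \eqref{estimate} in $\Om'$.

Let $F^*_m$ and $F^*$ be the Fenchel conjugates. Since $\int\sigma_m\cdot\na(u_m-u)=0$,
\[
\int_{\Om'}\big\{F_m(\na u)+F_m^*(\sigma_m)-\sigma_m\cdot\na u\big\}
=\int_{\Om'}\big\{F_m(\na u)-F_m(\na u_m)\big\}.
\]
The integrand on the left is non-negative. The upper limit of the right-hand side is non-positive, by the
minimality of $u$ and the inequality $f_m\ge f-f'(1)/m$. As $\liminf F_m^*(\sigma_m)\ge F^*(\sigma)$, Fatou's lemma gives
$F(\na u)+F^*(\sigma)=\sigma\cdot\na u$ almost everywhere.

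Because $F$ is strictly convex and superlinear, this means that $\na u=\na F^*(\sigma)$ with $\na F^*$ continuous. So
$u\in C^1$ and $\sigma\in\pa F(\na u)$ everywhere in $\Om'$, which is the required relation. In particular
$|\sigma|\le f'(|\na u|)$, so the bounds given by \eqref{estimate} do not depend on $\Om'$. We conclude by letting $\Om'$
exhaust $\Om$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{calib}]
Let $u_p$ minimize $\int_\Om(|\na u|^p/p-\sigma_0\cdot\na u)$ in $W^{1,p}(\Om)$. Its flux satisfies
$\int_\Om(\sigma_p-\sigma_0)\cdot\na\varphi=0$ for all $\varphi\in W^{1,p}(\Om)$. Hence $u_p$ is $p$-harmonic, and the choice
$\varphi=u_p$ gives $\fint_\Om|\sigma_p|^{p/(p-1)}\le1$. As $p\to1$, a subsequence converges weakly in $L^2(\Om)$ to a field
$\sigma$ with $|\sigma|\le1$, which has the same divergence and normal trace as $\sigma_0$. By Theorem \ref{main},
$\sigma\in C^{0,\gamma}_{\loc}(\Om)$.
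\end{proof}

\end{document}
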